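\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Inf}{\mathsf{I}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\us}{\underline{\sigma}}
\newcommand{\os}{\overline{\sigma}}

\title[$\beta$-transformations with holes in independent bases]{$\beta$-transformations with holes in independent bases: equality in Furstenberg's intersection inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

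\begin{document}

\begin{abstract}
For $\beta>1$, let $K_\beta(t)$ be the set of points whose orbit under $x\mapsto\beta x \pmod 1$ avoids the hole $[0,t)$. Allaart and Kong found the critical value $\tau(\beta)$ at which the dimension of this set drops to zero. We compute the dimension of the set of points that survive in two bases at once. If $\beta$ and $\gamma$ are multiplicatively independent real numbers and $t<\tau(\beta)$, then
\[
\dim_H\big(K_\beta(t)\cap K_\gamma(s)\big)=\dim_H K_\beta(t)+\dim_H K_\gamma(s)-1
\]
for all sufficiently small $s$. Thus the upper bound conjectured by Furstenberg, and proved for integer bases by Shmerkin and Wu, is attained, with no exceptional bases and no exceptional translations. The result extends to holes in any position, and to any number of bases whose reciprocal logarithms are rationally independent. For example, we obtain the exact dimension of the set of points of the middle-third Cantor set that omit a given digit in a large base other than a power of $3$.
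\end{abstract}

\maketitle

\section{Introduction}

Let $\beta>1$, and let $T_\beta(x)=\{\beta x\}$ be the $\beta$-transformation on $[0,1)$, where $\{\cdot\}$ denotes the fractional part. By a \emph{hole} we mean a finite union $H$ of subintervals of $[0,1)$, and we write $|H|$ for its total length. The \emph{survivor set} is
\[
K_\beta(H):=\{x\in[0,1): T_\beta^n(x)\notin H\ \ \forall n\ge0\},
\]
and we abbreviate $K_\beta(t):=K_\beta([0,t))$. For one base the size of $K_\beta(t)$ is well understood. Its dimension is a devil's staircase in $t$ \cite{Ur,KKLL}, and Allaart and Kong \cite{AK23,AK24} determined, for every $\beta>1$, the critical value $\tau(\beta)$ below which this dimension is positive.

Much less is known about the points that survive in two bases. Expansions in multiplicatively independent bases are expected to behave independently, so the codimension of $K_\beta(t)\cap K_\gamma(s)$ should be the sum of the two codimensions. One half of this prediction is Furstenberg's intersection conjecture \cite{Fu}, proved for integer bases by Shmerkin \cite{Sh} and Wu \cite{Wu}: the intersection is never larger than expected. The other half says that the intersection is no smaller than expected. This is what we prove.

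\begin{theorem}\label{thm:two}
Let $\beta,\gamma>1$ be real numbers with $\log\beta/\log\gamma$ irrational. The set $K_\beta(t)\cap K_\gamma(s)$ has Hausdorff and box dimension
\[
\dim_H K_\beta(t)+\dim_H K_\gamma(s)-1
\]
in each of the following cases:
\begin{enumerate}[{\rm(i)}]
\item $t<\tau(\beta)$ is arbitrary and $s\le s_0$, where $s_0=s_0(\beta,\gamma,t)>0$;
\item $s,t\le t_0$, where $t_0=t_0(\beta,\gamma)>0$.
\end{enumerate}
\end{theorem}

The formula can fail if $s$ is large or if the bases are dependent; see Section \ref{sec:last}. Part (i) is a special case of our main result, which allows several bases, general holes and arbitrary translations. We call $\beta_0,\dots,\beta_r>1$ \emph{independent} if $1/\log\beta_0,\dots,1/\log\beta_r$ are linearly independent over $\mathbb Q$. For two bases this is multiplicative independence. Given holes $H_0,\dots,H_r$ and real numbers $a_1,\dots,a_r$, put
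\[
\Sigma:=\big\{x\in K_{\beta_0}(H_0): \{x+a_i\}\in K_{\beta_i}(H_i)\ \text{for } i=1,\dots,r\big\}
\]
and
\[
d_i:=\dim_H K_{\beta_i}(H_i),\qquad D:=d_0+\dots+d_r.
\]

\begin{theorem}\label{thm:main}
Let $\beta_0>1$, and let $H_0$ be any hole with $d_0>0$. For all $r,N\in\N$ and $\gamma_0>1$ there is $t_0>0$ with the following property. Suppose that $\beta_1,\dots,\beta_r\ge\gamma_0$, that $\beta_0,\dots,\beta_r$ are independent, and that each of $H_1,\dots,H_r$ has at most $N$ components and total length at most $t_0$. Then for all $a_1,\dots,a_r\in\R$,
\[
\dim_H\Sigma=\dim_B\Sigma=D-r=d_0-\sum_{i=1}^r(1-d_i)>0.
\]
\end{theorem}

The threshold $t_0$ does not depend on $\beta_1,\dots,\beta_r$. In particular, it is not affected by how close the bases are to being dependent. Taking $\beta_0=3$, $H_0=(1/3,2/3)$ and a hole of length $1/q$ in base $q$ gives a concrete instance.

\begin{corollary}\label{cor:cantor}
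Let $q$ be a sufficiently large integer that is not a power of $3$. The set of points of the middle-third Cantor set whose base $q$ expansion omits a given digit has Hausdorff dimension
\[
\frac{\log2}{\log3}+\frac{\log(q-1)}{\log q}-1.
\]
\end{corollary}

The upper bound in Theorem \ref{thm:main} needs no assumption on the holes. We include its proof because the bases are arbitrary real numbers and because it follows quickly from the tool developed for the lower bound.

\begin{theorem}\label{thm:upper}
If $\beta_0,\dots,\beta_r$ are independent, then $\overline{\dim}_B\Sigma\le\max\{0,D-r\}$ for all holes and all translations.
\end{theorem}

The lower bound is proved by renormalization. We view $\Sigma$ as the intersection of a product of survivor sets with a line. Magnifying the line around a surviving point produces a new line, which we call a descendant. Since $H_1,\dots,H_r$ are small, every line has at least two descendants in the next generation. Let $\us>0$ be the growth exponent of the number of descendants of the \emph{worst} line, and suppose that $\us<D-r$. We show that the lines whose growth is close to $\us$ then form an exponentially small set. On the other hand, an entropy inequality shows that no branching family of descendants can stay in such a set. So even the worst line has many descendants that grow faster than $\us$, which is a contradiction.

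\subsection{Related literature}

The study of $K_2(t)$ goes back to Urba\'nski \cite{Ur}. Holes in other positions were treated by Glendinning and Sidorov \cite{GS} and by Clark \cite{Cl}. For the regularity of the dimension and its relation to bifurcation sets, see \cite{CT,BR,AKb}. All of these papers concern a single map.

Theorem \ref{thm:upper} is not the new part of this paper. For two integer bases it is contained in \cite{Sh,Wu}, and Austin \cite{Au} gave another proof. For more than two bases, see Corso and Shmerkin \cite{CS}. Proposition \ref{prop:entropy} below is a finite-scale form of an idea from \cite{Wu,Au}: the slope of the magnified line is driven by a rotation, so it is almost independent of the digits of one point, whereas two points determine it. The last observation was already used by Furstenberg \cite{Fu}. What we add is a way to obtain \emph{lower} bounds from this idea.

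The lower bounds known to us are of two kinds. Results of the first kind are sharp but concern typical parameters. The slicing theorems of Marstrand and Mattila \cite{Ma} give the expected dimension for almost every dilation and a positive measure set of translations, and the theory of stable intersections of Moreira and Yoccoz \cite{MY} requires a perturbation of the Cantor sets. Neither says anything about two given sets in a given position. Results of the second kind apply to given sets but are not sharp. They rest on Newhouse's gap lemma \cite{Ne} or on variants of Schmidt's game \cite{BFS,FY}. For integers with restricted digits in several bases, see \cite{EGRS,Yu}. As far as we know, the bound of Shmerkin and Wu had not been shown to be attained by any specified pair of invariant sets with $d_0,d_1<1<d_0+d_1$.

\subsection{Organization of the paper}

Section \ref{sec:prelim} collects the facts about a single base that we need. Section \ref{sec:lines} sets up the magnification of lines and proves the entropy inequality. Theorem \ref{thm:upper} is proved in Section \ref{sec:upper} and Theorem \ref{thm:main} in Section \ref{sec:lower}. Section \ref{sec:last} completes the proof of Theorem \ref{thm:two} and discusses the hypotheses.

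\section{Preliminaries}\label{sec:prelim}

In this section $\beta>1$, the hole $H$ has at most $N$ components, and $d:=\dim_H K_\beta(H)$. For an interval $I$ and $\rho>0$, we write $I^{[\rho]}$ for the concentric open interval of length $\rho|I|$.

\subsection{Names and safe intervals}

To get estimates that are uniform in $\beta$, we work with
\[
F:\R\to[0,\beta),\qquad F(x):=\beta\{x\},
\]
which satisfies $\{F^kx\}=T_\beta^k\{x\}$. The \emph{$k$-name} of $x$ is the word $(\lfloor F^jx\rfloor)_{0\le j<k}$. For $k\geq1$, the points with a given $k$-name form an interval of length at most $\beta^{1-k}$, on which $F^k$ is affine with slope $\beta^k$. The nonempty intersections of these intervals with an interval $I$ are the \emph{branches} of $F^k$ on $I$.

Put $O:=\Z\cup(\overline H+\Z)$. An interval $I$ is \emph{$k$-safe} if $F^jI\cap O=\emptyset$ for $0\le j<k$. In that case $F^k$ is affine on $I$. Integer translates of $k$-safe intervals are $k$-safe. Apart from countably many points, $K_\beta(H)$ consists of the $x\in(0,1)$ whose $F$-orbit misses $O$.

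The next lemma restates Raith's formula \cite{Ra}, according to which $d\log\beta$ is the topological entropy of the survivor set.

\begin{lemma}\label{lem:raith}
Let $B\subset\R$ be bounded. The points $x\in B$ with $\{F^jx\}\notin H$ for $0\le j<k$ have at most $\beta^{dk+o(k)}$ different $k$-names.
\end{lemma}

We say that $I$ \emph{fills at time $j$} if the image of some branch of $F^j$ on $I$ contains an interval $(l,l+1)$ with $l\in\Z$. The following is a variant of an observation of Bugeaud and Wang \cite{BW}.

\begin{lemma}\label{lem:branches}
Let $I$ be an interval and $k\ge1$.
\begin{enumerate}[{\rm(i)}]
\item If $|I|\beta^{k-1}<1$, then $F^k$ has at most $k+1$ branches on $I$, and the set $I\cap\bigcup_{j<k}F^{-j}O$ is a union of at most $(N+2)k^2$ intervals, each of length at most $|H|$.
\item If $|I|\beta^k\ge2(k+1)$, then $I$ fills at some time $j\le k$.
\end{enumerate}
\end{lemma}

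\begin{proof}
Suppose that $I$ does not fill at any time $j<k$. We claim that for $j\le k$ the map $F^j$ has at most $j+1$ branches on $I$, and that the image of each branch other than the leftmost has left endpoint $0$. Assume this for some $j<k$. An image with left endpoint $0$ lies in $[0,1)$, so it is not split at the next step, and its next image again starts at $0$. The image of the leftmost branch contains at most one integer. So it splits into at most two parts, and the right part is mapped to an interval starting at $0$. This proves the claim.

In case (i) the claim applies. There are at most $k^2$ branches of the maps $F^0,\dots,F^{k-1}$ on $I$. Each has an image of length less than $1$, which meets $O$ in at most $N+2$ intervals. This gives (i). In case (ii), if $I$ does not fill before time $k$, then some branch of $F^k$ has an image of length at least $2$.
\end{proof}

\subsection{Loops}

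Given $\kappa>0$, call $k$ a \emph{good time} for $x$ if the open ball $B(x,\kappa\beta^{-k})$ is $k$-safe.

\begin{lemma}\label{lem:good}
For $\delta>0$ and $\gamma_0>1$ there is $\kappa=\kappa(N,\gamma_0,\delta)\in(0,1)$ such that, if $\beta\ge\gamma_0$, the points of $K_\beta(H)$ with only finitely many good times form a set of Hausdorff dimension at most $\delta$.
\end{lemma}

\begin{proof}
Each maximal $k$-safe interval has two \emph{$k$-tips}, namely the sets of its points within distance $\kappa\beta^{-k}$ of either endpoint. If the orbit of $x$ misses $O$ and $k$ is not a good time for $x$, then $x$ lies in a $k$-tip. Let $q$ be the least integer with $\kappa\beta^q\ge1$. The image of a $k$-tip under $F^k$ has length at most $\kappa$, and $\kappa\beta^{q-1}<1$. By Lemma \ref{lem:branches} (i), a $k$-tip therefore meets at most $Q:=2(N+2)q^2+2$ of the $(k+q)$-tips. Hence the points with no good time after $k$ form a set of dimension at most
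\[
\frac{\log Q}{q\log\beta}\le\frac{\log Q}{\log(1/\kappa)}.
\]
Since $q\le1+\log(1/\kappa)/\log\gamma_0$, this tends to $0$ with $\kappa$.
\end{proof}

Let $J\subseteq(0,1)$ be an open interval. A \emph{loop of length $n$} in $J$ is an open interval $W\subseteq J$ such that $W^{[3]}$ is $n$-safe and $F^nW$ is an integer translate of $J$. Let $\W_n$ be the set of these loops, and let $\phi_W$ be the increasing affine map of $\R$ that sends $J$ onto $W$. Distinct loops of the same length are disjoint. If $W\in\W_n$ and $W'\in\W_m$, then $\phi_W(W')\in\W_{n+m}$.

The next lemma is a form of the horseshoe theorems of Misiurewicz and Szlenk \cite{MS} and Hofbauer \cite{Ho}.

\begin{lemma}\label{lem:loops}
Suppose $\beta\ge\gamma_0$ and $d>\delta$, and let $\kappa=\kappa(N,\gamma_0,\delta)$. There is an interval $J$ with $|J|\ge\kappa/4$ such that
\begin{equation}\label{eq:growth}
\limsup_{n\to\infty}\frac{\log\#\W_n}{n\log\beta}\ge d.
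\end{equation}
\end{lemma}

\begin{proof}
Divide $(0,1)$ into $\lceil2/\kappa\rceil$ open intervals of equal length. For each of them, $J$, let $K_J$ be the set of $x\in J\cap K_\beta(H)$ that have infinitely many good times $k$ with $T_\beta^kx\in J$. With countably many exceptions, every point of $K_\beta(H)$ with infinitely many good times has an iterate in some $K_J$. By Lemma \ref{lem:good}, some $K_J$ has dimension $d$.

If $k$ is a good time for $x\in K_J$ and $T_\beta^kx\in J$, then $B(F^kx,\kappa)$ contains an integer translate of $J^{[3]}$. So $x$ lies in a loop of length $k$, provided $k$ is large. Thus every point of $K_J$ lies in infinitely many loops. It follows that $\sum_n\#\W_n\,\beta^{-d'n}=\infty$ for each $d'<d$, which gives \eqref{eq:growth}.
\end{proof}

\subsection{Small holes}

When the hole is small, the loops can be reached from everywhere.

\begin{lemma}\label{lem:small}
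Let $\delta>0$, $\gamma_0>1$, $\xi\in(0,1)$ and $\kappa=\kappa(N,\gamma_0,\delta)$. There is $t_1=t_1(N,\gamma_0,\delta,\xi)>0$ such that the following holds whenever $\beta\ge\gamma_0$, $|H|\le t_1$ and $\delta<d'<d$. For every interval $I$ of length $\xi$ there are a compact set $X\subset I$ with $\dim_HX>d'$ and integers $a,p\ge1$ such that
\begin{equation}\label{eq:margin}
B\big(x,\tfrac14\kappa\beta^{-k}\big)\ \text{is $k$-safe for all $x\in X$ and $k\in a+p\N$.}
\end{equation}
\end{lemma}

\begin{proof}
Take $J$ from Lemma \ref{lem:loops} and $p$ with $\#\W_p>\beta^{d'p}$. The attractor $X'$ of the maps $\phi_W$, $W\in\W_p$, has dimension greater than $d'$. For $k\in p\N$ it is covered by the closures of loops of length $k$, so it satisfies \eqref{eq:margin} with $a=0$.

Call $v\in(0,1)$ \emph{reachable} if, for some $j$, the map $T_\beta^j\circ\{\cdot\}$ sends a $j$-safe subinterval of $I$ affinely onto a neighborhood of $v$. We claim that $T_\beta^ix$ is reachable for some $x\in X'$ and $i\ge0$. Put $\Gamma:=4(N+3)/\xi$, and assume $t_1\le\xi/2$.

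If $\beta>\Gamma$, then $I\setminus O$ contains an interval of length at least $\xi/(2N+6)$. Its image under $F$ is longer than $2$, so every $v$ is reachable.

Suppose $\beta\le\Gamma$, and fix $k_*$ with $\xi\gamma_0^{k}\ge2(k+1)$ for $k=k_*$. By Lemma \ref{lem:branches} (ii), some $F^j$ with $j\le k_*$ maps an open subinterval of $I$, lying in one branch, onto an interval $(l,l+1)$. Each of the earlier images lies between consecutive integers. So the unreachable points lie in a union $U$ of at most $Nk_*$ closed intervals, of total length at most $k_*\Gamma^{k_*}t_1$. Apply Lemma \ref{lem:good} to the hole $[0,1)\setminus U$, with $\kappa':=\kappa(Nk_*+1,\gamma_0,\delta)$. If $t_1$ is so small that $|U|<\kappa'/\Gamma$, no point has a good time $k\geq 1$ for this hole. Hence the points whose orbit stays in $U$ form a set of dimension at most $\delta$. Since $\dim_HX'>\delta$, the claim follows.

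Now choose a loop $W$ with $x\in\overline W$, whose length is a multiple of $p$ greater than $i$. Take it so long that $T_\beta^i(W^{[3]})$ lies in the neighborhood given by the claim. Let $X$ be the preimage of $T_\beta^i\phi_W(X')$ in the corresponding $j$-safe subinterval of $I$. Then $X$ is similar to $X'$ and satisfies \eqref{eq:margin} for a suitable $a$.
\end{proof}

\section{Magnifying lines}\label{sec:lines}

\subsection{The skew product}

Let $\beta_0,\dots,\beta_r$ be independent, and let $F_i(x):=\beta_i\{x\}$. Fix $m_0\in\N$ and $c\in(0,1]$, and put
\[
b:=\beta_0^{m_0},\qquad \om_i:=\frac{\log b}{\log\beta_i}\quad(1\le i\le r).
\]
We write $\lg$ for the logarithm to base $b$, and we measure entropy $\Ent$ and mutual information $\Inf$ in this base. Identify the torus $\T^r$ with $(0,1]^r$. For $\theta\in\T^r$ define
\[
k_i(n,\theta):=\lceil\theta_i+n\om_i\rceil-1,\qquad \la_i(\theta):=c\beta_i^{1-\theta_i}\in[c,c\beta_i).
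\]
Then $k_i(0,\theta)=0$, $k_i(n+m,\theta)=k_i(n,\theta)+k_i(m,\theta+n\om)$, and
\begin{equation}\label{eq:slope}
\beta_i^{k_i(n,\theta)}\la_i(\theta)=b^n\la_i(\theta+n\om).
\end{equation}

Let $\Omega:=[0,1)\times[0,R)^r$ with $R:=1+\max_i\beta_i$. Define $S$ on $\T^r\times\Omega$ by
\[
S(\theta,x):=\big(\theta+\om,\ T_{\beta_0}^{m_0}x_0,\ F_1^{k_1(1,\theta)}x_1,\dots,F_r^{k_r(1,\theta)}x_r\big).
\]
The \emph{intercept} $y(\theta,x):=(x_i-\la_i(\theta)x_0)_{1\le i\le r}$ specifies the line through $x$ with direction $(1,\la(\theta))$. The \emph{name} $w_n(\theta,x)$ consists of the first $nm_0$ digits of $x_0$ in base $\beta_0$ and the $k_i(n,\theta)$-names of the $x_i$. We record three properties.
\begin{enumerate}[(P1)]
\item The name $w_{n+m}$ is the coordinatewise concatenation of $w_n$ and $w_m\circ S^n$. The name $w_n$ takes at most $b^{(r+1)n+o(n)}$ values and determines $x$ up to $O(b^{-n})$.
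\item The triple $(\theta,y,w_n)$ determines $y\circ S^n$. This follows from \eqref{eq:slope}.
\item If $\theta$ and $y$ are fixed and $x_0$ ranges over an interval of length at most $b^{-n}$, then $w_n$ takes $O(n^{r+1})$ values. This follows from Lemma \ref{lem:branches} (i).
\end{enumerate}

Independence of the bases is used only through the fact that $1,\om_1,\dots,\om_r$ are rationally independent. One consequence is the following standard lemma (cf.\ \cite{Fur}).

\begin{lemma}\label{lem:uniform}
Let $f_n:\T^r\to\R$ be Riemann integrable, with $f_{n+m}(\theta)\ge f_n(\theta)+f_m(\theta+n\om)$. If $\sigma:=\sup_n\frac1n\int f_n$ is finite, then $\inf_\theta f_n(\theta)\ge\sigma n-o(n)$.
\end{lemma}

\begin{proof}
For fixed $L$ we have $f_n(\theta)\ge\sum_{j<\lfloor n/L\rfloor}f_L(\theta+jL\om)-O(1)$. By Weyl's theorem the sum is $\frac nL\int f_L+o(n)$, uniformly in $\theta$.
\end{proof}

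We will apply this to functions obtained by minimizing or maximizing a count over all lines with direction $(1,\la(\theta))$. On each of the finitely many boxes where all $k_i(n,\cdot)$ are constant, such a function is semialgebraic in $\la(\theta)$. It is therefore Riemann integrable, and extremal lines and points can be chosen measurably in $\theta$.

\subsection{The entropy inequality}

Let $\Theta_n$ and $Y_n$ be the cubes containing $\theta$ and $y$ in the grid of mesh $1/\lceil b^n\rceil$. The cubes are products of intervals that are open on the left and closed on the right. The next proposition says that when a line is magnified around a point that is not too predictable, the intercept becomes spread out.

\begin{proposition}\label{prop:entropy}
For $\ep\in(0,1/2)$ there is $A\in\N$, depending only on $\ep$, with the following property. Let $L\in\N$, let $n_0$ be a sufficiently large multiple of $L$, and put $M:=An_0$. Let $(\theta,x)$ be a random point of $\T^r\times\Omega$ with $\theta$ uniformly distributed. Let $m$ be independent of it and uniform on $\{0,L,\dots,M-L\}$. Put $(\theta',x'):=S^m(\theta,x)$ and $y':=y(\theta',x')$, and evaluate $w_n,\Theta_n,Y_n$ at $(\theta',x')$. Suppose that
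\begin{equation}\label{eq:NC}
\EE\,\sup_I\PP(x_0'\in I\mid\theta',y')\le\ep,
\end{equation}
where $I$ ranges over intervals of length $b^{-\ep n_0}$. Then there is $n\in[n_0,M]$ such that
\[
\Inf(w_n;Y_n\mid\Theta_n)\ge r(1-15\ep)n.
\]
\end{proposition}

Note that \eqref{eq:NC} holds as soon as it holds with a finer conditioning.

\begin{proof}
Put $q:=\lceil1/\ep\rceil$, $A:=q^{q+1}$ and $n_j:=q^jn_0$. The error terms below refer to $n_0\to\infty$ and do not depend on the law of $(\theta,x)$.

\emph{Step 1: one point says little about the slope.} Let $n=n_j$ with $j<q$, and let $0\le i<q$. Since $in\le\ep M$ is a multiple of $L$, the laws of $(\theta',x')$ and $S^{in}(\theta',x')$ are within $\ep$ in total variation. In both, the first coordinate is uniform. The pair $(w_n,\Theta_n)$ takes at most $b^{(2r+1)n+o(n)}$ values. Moreover, $\Theta_n$ determines $\Theta_n\circ S^{in}$ up to $2^r$ possibilities. Hence
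\begin{align*}
\Ent(w_n\circ S^{in}\mid\Theta_n)&\le\Ent(w_n\circ S^{in}\mid\Theta_n\circ S^{in})+O(1)\\
&\le\Ent(w_n\mid\Theta_n)+(2r+1)\ep n+o(n).
\end{align*}
By (P1), $\Ent(w_{qn})\le\Ent(\Theta_n)+\sum_{i<q}\Ent(w_n\circ S^{in}\mid\Theta_n)$. Since $\Ent(\Theta_n)=rn+O(1)$, we get
\[
\frac{\Ent(w_{qn})}{qn}\le\frac{\Ent(w_n)}{n}-\frac{\Inf(w_n;\Theta_n)}{n}+(3r+1)\ep+o(1).
\]
Sum this over $j<q$, and use $\Ent(w_{n_0})/n_0\le r+1+o(1)$. We find $n=n_j$ with
\begin{equation}\label{eq:onepoint}
\Inf(w_n;\Theta_n)\le(4r+2)\ep n+o(n)\le6r\ep n+o(n).
\end{equation}
Fix this $n$ and drop it from the notation.

\emph{Step 2: two points determine the slope.} Let $(\theta'',x'')$ be a copy of $(\theta',x')$ that is conditionally independent of it given $(\Theta,Y)$, and let $w''$ be its name. By \eqref{eq:NC}, the event
\[
|x_0'-x_0''|\ge\tfrac12b^{-\ep n_0}
\]
has probability at least $1-\ep$. The two points share $\Theta$ and $Y$, so
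\[
x_i'-x_i''=\la_i(\theta')(x_0'-x_0'')+O(b^{-n})\qquad(1\le i\le r).
\]
On the above event, $w$ and $w''$ therefore determine $\la(\theta')$ up to $O(b^{\ep n-n})$. They thus determine $\Theta$ up to $O(b^{r\ep n})$ possibilities. Hence $\Ent(\Theta\mid w,w'')\le2r\ep n+O(1)$, that is,
\begin{equation}\label{eq:twopoints}
\Inf(\Theta;w,w'')\ge r(1-2\ep)n-O(1).
\end{equation}
On the other hand, conditional independence gives $\Ent(w''\mid w,\Theta)\ge\Ent(w\mid\Theta,Y)$. So
\[
\Inf(\Theta;w,w'')\le2\Ent(w)-\Ent(w\mid\Theta)-\Ent(w\mid\Theta,Y)=2\,\Inf(w;\Theta)+\Inf(w;Y\mid\Theta).
\]
Together with \eqref{eq:onepoint} and \eqref{eq:twopoints}, this proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

We may assume that all the survivor sets are nonempty. Take $m_0=1$ and $c=1$. Say that $(\theta,x)$ \emph{survives $n$ steps} if $T_{\beta_0}^jx_0\notin H_0$ for $j<n$ and $\{F_i^jx_i\}\notin H_i$ for $j<k_i(n,\theta)$, $1\le i\le r$. Define
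\[
g_n(\theta):=\max_{z\in\R^r}\lg\#\big\{w_n(\theta,x): x\in\Omega,\ y(\theta,x)=z,\ (\theta,x)\text{ survives $n$ steps}\big\}.
\]
By (P1) and (P2), $g_{n+m}(\theta)\le g_n(\theta)+g_m(\theta+n\om)$. Put $\os:=\inf_n\frac1n\int g_n$. Lemma \ref{lem:uniform}, applied to $-g_n$, gives
\begin{equation}\label{eq:gbound}
g_n(\theta)\le\os n+o(n)\qquad\text{uniformly in }\theta.
\end{equation}
For $\theta=(1,\dots,1)$ all $\la_i(\theta)$ equal $1$, so $\Sigma$ is covered by $b^{g_n(\theta)}$ intervals of length $b^{-n}$. Hence $\overline{\dim}_B\Sigma\le\os$. It remains to show that $\os>0$ implies $\os\le D-r$.

Fix $\ep\in(0,1/2)$, take $L=1$, and let $M=An_0$ be large. For each $\theta$, choose a line attaining the maximum in $g_{2M}(\theta)$, and choose one surviving point on it for each of the $b^{g_{2M}(\theta)}$ names. Let $\theta$ be uniform, and let $x$ be uniform among these points.

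We check \eqref{eq:NC}. Let $j:=\lfloor\ep n_0\rfloor$ and $m<M$. Given $\theta$, the name $w_m(\theta,x)$ takes at most $b^{g_m(\theta)}$ values, and each of them determines $y'$. By (P3), at most $O(j^{r+1})\,b^{\max g_{2M-m-j}}$ of the chosen points have a given value of $w_m$ and have $x_0'$ in a given interval of length $b^{-\ep n_0}$. So by \eqref{eq:gbound},
\[
\EE\Big[\sup_I\PP(x_0'\in I\mid\theta,m,w_m(\theta,x))\ \Big|\ \theta,m\Big]\le b^{\os(2M-j)+o(M)-g_{2M}(\theta)}.
\]
Since $\int g_{2M}\ge2\os M$, the bound \eqref{eq:gbound} and Markov's inequality show that $g_{2M}(\theta)\ge\os(2M-j/2)$ outside a set of measure $o(1)$. As $j$ is proportional to $M$ and $\os>0$, condition \eqref{eq:NC} follows.

Let $n$ be given by Proposition \ref{prop:entropy}. For each $m<M$, the chain rule and \eqref{eq:gbound} give
\[
2\os M\le\Ent(w_{2M}\mid\theta)\le\os m+\Ent(w_n\circ S^m\mid\theta,w_m)+\os(2M-m-n)+o(M),
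\]
where the names are evaluated at $(\theta,x)$. Now average over $m$. The pair $(\theta',y')$ is determined by $(\theta,m,w_m)$, and $M\le An$. So, with names now evaluated at $(\theta',x')$,
\[
\Ent(w_n\mid\Theta_n,Y_n)\ge\os n-o(n).
\]
By Lemma \ref{lem:raith}, $\Ent(w_n\mid\Theta_n)\le Dn+o(n)$. Subtracting,
\[
r(1-15\ep)n\le\Inf(w_n;Y_n\mid\Theta_n)\le(D-\os)n+o(n).
\]
Letting $n_0\to\infty$ and then $\ep\to0$ gives $\os\le D-r$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:lower}

We prove the following more precise statement.

\begin{proposition}\label{prop:main}
Let $d_0>0$, and let $J$ be an interval whose loops for $(\beta_0,H_0)$ satisfy \eqref{eq:growth} with $d=d_0$. Suppose that $m_0$ and $b=\beta_0^{m_0}$ satisfy
\begin{equation}\label{eq:manyloops}
\#\W_{m_0}\ge2+4r(N+2)\Big(1+\frac{\log b}{\log\gamma_0}\Big)^2.
\end{equation}
Then the conclusion of Theorem \ref{thm:main} holds with $t_0$ depending only on $r,N,\gamma_0,b$ and $|J|$.
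\end{proposition}

Lemma \ref{lem:loops} provides such an interval $J$. The right side of \eqref{eq:manyloops} is quadratic in $m_0$, so a suitable $m_0$ exists. Hence Theorem \ref{thm:main} follows from the proposition.

We fix the constants as follows. Note that $b\ge\#\W_{m_0}>3$. Put $\delta:=\frac12\lg2$ and $\kappa:=\kappa(N,\gamma_0,\delta)$. Let $c:=b^{-e}$, where $e\in\N$ is so large that
\[
3bc\le1\qquad\text{and}\qquad 16c\le\kappa.
\]
Put $Q:=\lceil10/(c|J|)\rceil$ and
\[
t_0:=\min\big\{c|J|/b,\ t_1(N,\gamma_0,\delta,1/Q)\big\}.
\]
From now on the bases and holes are as in Theorem \ref{thm:main}, and we use the notation of Section \ref{sec:lines} with these $m_0$ and $c$.

\subsection{Counting windows}

A \emph{window of level $n$} is a loop of length $nm_0$ in $J$. It is an interval of length $|J|b^{-n}$. The only window of level $0$ is $J$. A \emph{position} is a pair $P=(\theta,z)\in\T^r\times\R^r$, and it defines the maps
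\[
\ell_i(u):=z_i+\la_i(\theta)u\qquad(1\le i\le r).
\]
A window $W$ of level $n$ is \emph{admissible} for $P$ if, for every $i$, the interval $\ell_i(W^{[3]})$ is $k_i(n,\theta)$-safe for $(\beta_i,H_i)$. It is \emph{weakly admissible} if the same holds with $W^{[2]}$ in place of $W^{[3]}$. In the latter case, by \eqref{eq:slope}, the maps $F_i^{k_i(n,\theta)}\circ\ell_i\circ\phi_W$ are affine on $J^{[2]}$ with slopes $\la_i(\theta+n\om)$. They define a new position
\[
P_W=(\theta+n\om,z_W).
\]
Let $\nu_n(P)$ be the number of admissible windows of level $n$. It is $\Z^r$-periodic in $z$.

\begin{lemma}\label{lem:windows}\mbox{}
\begin{enumerate}[{\rm(i)}]
\item For $m\ge1$ we have $\nu_{n+m}(P)\ge\sum_W\nu_m(P_W)$, where $W$ ranges over the weakly admissible windows of level $n$.
\item $\nu_1(P)\ge2$ for all $P$. Hence $\nu_n(P)$ increases with $n$, and $2^n\le\nu_n(P)\le b^n$.
\item There is $h\in\N$ such that for $n\geq h$ the following holds. If $0\le\theta_i^*-\theta_i\le b^{-n}$ and $|z_i^*-z_i|\le b^{-n}$ for all $i$, then $\nu_n(\theta,z)\ge\nu_{n-h}(\theta^*,z^*)$.
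\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $W'$ has level $m\geq 1$, then $\phi_W(W')^{[3]}\subseteq W^{[2]}$. So if $W'$ is admissible for $P_W$, then $\phi_W(W')$ is admissible for $P$.

(ii) Fix $i$, and let $k:=k_i(1,\theta)\le1+\log b/\log\gamma_0$. If $k=0$, the $i$th condition excludes no window. Otherwise put $I:=\ell_i(J^{[3]})$. By \eqref{eq:slope}, $|I|\beta_i^{k-1}<3bc\le1$. By Lemma \ref{lem:branches} (i), the $i$th condition is met by every $W$ for which $W^{[3]}$ avoids at most $(N+2)k^2$ specified intervals. Each of these has length at most $t_0/c\le|J|/b$, so it excludes at most four windows of level $1$. By \eqref{eq:manyloops}, at least two windows remain.

(iii) Over $J^{[3]}$, the maps $\ell_i$ and $\ell_i^*$ of the two positions differ by $O(b^{-n})$. So if $h$ is large, then $\ell_i(W^{[2]})\subseteq\ell_i^*(W^{[3]})$ for every window $W$ of level $n-h$. Also $k_i(n-h,\theta)\le k_i(n-h,\theta^*)$. Thus a window of level $n-h$ that is admissible for $(\theta^*,z^*)$ is weakly admissible for $(\theta,z)$. Now apply (i) and (ii).
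\end{proof}

Define the growth exponent of the worst position by
\[
f_n(\theta):=\min_z\lg\nu_n(\theta,z),\qquad\us:=\sup_n\frac1n\int f_n.
\]
By Lemma \ref{lem:windows}, the sequence $f_n$ is superadditive and $\lg2\le\us\le1$. Lemma \ref{lem:uniform} gives
\begin{equation}\label{eq:fbound}
\lg\nu_n(P)\ge\us n-o(n)\qquad\text{uniformly in }P.
\end{equation}

\begin{lemma}\label{lem:dimlower}
We have $\dim_H\Sigma\ge\us$. In particular, $d_i>\delta$ for all $i$.
\end{lemma}

\begin{proof}
Take a window $W$ of level $e$. The maps $\ell_i:=\phi_W+a_i$ have slope $c$, so they define a position $P$ with $\theta=(1,\dots,1)$. Given $\ep>0$, choose $L$ with $\nu_L\ge b^{(\us-\ep)L}$ at all positions. Starting from $P$, pass repeatedly to admissible windows of level $L$. By the mass distribution principle, the resulting Cantor set $C$ has dimension at least $\us-\ep$. Every $u\in C$ lies in $V^{[3]}$ for admissible windows $V$ of arbitrarily high level. Hence $\phi_W(C)\subseteq\Sigma$.
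\end{proof}

In view of Theorem \ref{thm:upper}, it remains to prove that $\us\ge D-r$. \emph{For the rest of this section we assume that $\us<D-r$.}

\subsection{Almost all positions do better}

Let $U$ be uniformly distributed on the cube $[-|J|/2,|J|/2]^r$, and write $\la(\theta)U$ for the coordinatewise product. Put
\[
\Phi_L(\theta):=\min_z\EE\,\lg\nu_L\big(\theta,z+\la(\theta)U\big).
\]
On each box where all $k_i(L,\cdot)$ are constant, the expectation is jointly continuous in $(\theta,z)$, and it is periodic in $z$. So $\Phi_L$ is Riemann integrable.

\begin{lemma}\label{lem:average}
There is $L\in\N$ with $\int\Phi_L>\us L$.
\end{lemma}

\begin{proof}
Choose $\sigma'$ with $\us<\sigma'<D-r$, and choose $d_i'\in(\delta,d_i)$ with $\sum_{i=0}^rd_i'>r+\sigma'$. By \eqref{eq:growth} and composition of loops, there is $p_0$ such that the number of windows of level $p_0$ exceeds $b^{d_0'p_0}$. Let $X_0$ be the part of the corresponding self-similar set that lies in one of its basic intervals of length at most $|J|/4$. Then $\dim_HX_0>d_0'$, and for each $n\in p_0\N$ the closures of the windows of level $n$ cover $X_0$.

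For $1\le i\le r$ and each interval $[j/Q,(j+1)/Q]$, Lemma \ref{lem:small} provides a compact subset $X_i$ with $\dim_HX_i>d_i'$ that satisfies \eqref{eq:margin} for some $a_i^*,p_i$. We choose these sets periodically in $j$. Up to integer translations this gives finitely many products
\[
X=X_0\times X_1\times\dots\times X_r,
\]
each of Hausdorff dimension greater than $r+\sigma'$. For a position $P=(\theta,z)$, consider the slice
\[
X(P):=\{u\in X_0:\ell_i(u)\in X_i\text{ for }1\le i\le r\}.
\]

We use the Marstrand--Mattila slicing theorem \cite[Theorem 10.10]{Ma} in the following form: if a compact set in $\R^{r+1}$ has Hausdorff dimension greater than $r+\sigma'$, then for almost every direction, the lines in that direction that meet it in dimension greater than $\sigma'$ form a set of positive measure. The map $\theta\mapsto(1,\la(\theta))$ parametrizes an open set of directions diffeomorphically. Hence there are $n_*\in\N$, $\eta>0$ and a set $\Xi\subseteq\T^r$ of measure at least $1/2$ with the following property. For each $\theta\in\Xi$ and each $X$, there is a set $G(\theta,X)\subset\R^r$ of measure at least $\eta$ such that, for $z\in G(\theta,X)$ and $n\ge n_*$, the slice $X(\theta,z)$ cannot be covered by fewer than $b^{\sigma'n}$ intervals of length $b^{-n}$.

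Fix $\theta\in\Xi$, $X$ and $z\in G(\theta,X)$. Call $n$ \emph{aligned} if $n\in p_0\N$ and, for all $1\le i\le r$,
\[
k_i(n,\theta)\in a_i^*+p_i\N\qquad\text{and}\qquad\la_i(\theta+n\om)\le2c.
\]
The rotation of $\T^r$ by $(p_0\om_i/p_i)_i$ is minimal. So the aligned $n$ occur with gaps bounded by a constant $C$ that does not depend on $\theta$ or $X$. Let $n\ge n_*$ be aligned, and let $W$ be a window of level $n$ whose closure contains a point $u\in X(\theta,z)$. By \eqref{eq:slope}, $\ell_i(W^{[3]})$ lies in the ball about $\ell_i(u)\in X_i$ of radius
\[
2|J|\la_i(\theta)b^{-n}\le4c\,\beta_i^{-k_i(n,\theta)}\le\tfrac14\kappa\beta_i^{-k_i(n,\theta)}.
\]
By \eqref{eq:margin}, $W$ is admissible. Thus $\nu_n(\theta,z)\ge b^{\sigma'n}$, and by monotonicity
\begin{equation}\label{eq:rich}
\lg\nu_L(\theta,z)\ge\sigma'(L-C)\qquad\text{for all large $L$ and all }z\in G(\theta,X).
\end{equation}

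Now let $\theta\in\Xi$ and let $z^0\in\R^r$ be arbitrary. Fix $u_0\in X_0$, and take $X_i$ in a grid interval containing $z_i^0+\la_i(\theta)u_0$. If the slice $X(\theta,z)$ is nonempty, then
\[
|z_i-z_i^0|\le\frac1Q+\frac{\la_i(\theta)|J|}4<\frac{\la_i(\theta)|J|}2.
\]
So $z^0+\la(\theta)U$ lies in $G(\theta,X)$ with probability at least some $\eta'>0$, which is independent of $\theta$, $z^0$ and $L$. We use \eqref{eq:rich} on this event and \eqref{eq:fbound} everywhere else, and obtain
\[
\int\Phi_L\ge\us L+\tfrac12\eta'(\sigma'-\us)L-o(L).\qedhere
\]
\end{proof}

Iterating this gain on average gives a large deviation bound.

\begin{lemma}\label{lem:LD}
There is $\rho\in(0,1)$ such that for every bounded set $B\subset\R^r$, all large $n$ and all $\theta\in\T^r$, the set
\[
\{z\in B:\lg\nu_n(\theta,z)<(\us+\rho)n\}
\]
has Lebesgue measure $O(b^{-\rho n})$, uniformly in $\theta$.
\end{lemma}

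\begin{proof}
Choose $L$ and $\rho_0>0$ with $\int\Phi_L\ge(\us+4\rho_0)L$. Let $U_0,U_1,\dots$ be independent copies of $U$. Given $\theta$ and $z^0$, put
\[
z^{j+1}:=z^j+b^{-jL}\la(\theta)U_j,\qquad P^j:=(\theta,z^j),\qquad\theta^j:=\theta+jL\om.
\]
Let $W$ be a window of level $jL$ that is admissible for $P^j$, and write $P^j_W=(\theta^j,z_W)$. Passing from $P^j$ to $P^{j+1}$ moves $\ell_i$ by at most $\la_i(\theta)|W|/2$. So $W$ is weakly admissible for $P^{j+1}$, and by \eqref{eq:slope},
\[
P^{j+1}_W=\big(\theta^j,\ z_W+\la(\theta^j)U_j\big).
\]
Let $\zeta_j$ be the average of $\lg\nu_L(P^{j+1}_W)$ over these $W$. By Lemma \ref{lem:windows} (i) and concavity of the logarithm,
\[
\lg\nu_{(j+1)L}(P^{j+1})\ge\lg\nu_{jL}(P^j)+\zeta_j.
\]
Moreover,
\[
0\le\zeta_j\le L\qquad\text{and}\qquad\EE[\zeta_j\mid U_0,\dots,U_{j-1}]\ge\Phi_L(\theta^j).
\]
By Weyl's theorem, $\sum_{j<k}\Phi_L(\theta^j)\ge(\us+3\rho_0)kL$ for all large $k$ and all $\theta$. The Azuma--Hoeffding inequality now gives
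\[
\PP\big(\lg\nu_{kL}(\theta,z^k)<(\us+2\rho_0)kL\big)\le\exp(-\rho_0^2k/2).
\]

Since $\sum_{j\ge1}b^{-jL}\le1/2$, the density of $z^k$ agrees with that of $z^1$ on the cube $z^0+[-c|J|/4,c|J|/4]^r$. In particular, it is bounded below there, uniformly in $k$ and $\theta$. Cover $B$ by finitely many such cubes, take $k=\lfloor n/L\rfloor$, and use $\nu_n\ge\nu_{kL}$.
\end{proof}

\subsection{Escaping from the worst position}

We now derive the contradiction. Put $\ep:=\rho/(45r)$, let $A$ be given by Proposition \ref{prop:entropy}, and put $\ep':=\rho/(8A)$. Because $A$ does not depend on $L$, we may choose $L$ next. By \eqref{eq:fbound}, take it so that
\begin{equation}\label{eq:greedy}
\nu_L(P)\ge b^{(\us-\ep')L}\qquad\text{for all }P.
\end{equation}
Let $n_0$ be a large multiple of $L$, and put $M:=An_0$.

Let $\theta$ be uniform, and let $P=(\theta,z(\theta))$, where $z(\theta)\in[0,1)^r$ attains the minimum in $f_{2M}(\theta)$. Define random admissible windows
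\[
J=W_0\supset W_L\supset W_{2L}\supset\dots\supset W_{2M},
\]
where $W_k$ has level $k$, by the rule $W_{k+L}:=\phi_{W_k}(W')$. Here $W'$ is chosen uniformly among the admissible windows of level $L$ for $P_{W_k}$. Let $u$ be the midpoint of $W_{2M}$, and put
\[
x:=(u,\ell_1(u),\dots,\ell_r(u))\in\Omega.
\]
In the notation of Proposition \ref{prop:entropy}, we then have $(\theta',y')=P_{W_m}=:P'$.

Condition \eqref{eq:NC} holds for large $n_0$. Indeed, let $j:=L\lfloor\ep n_0/L\rfloor$. Given $\theta$, $m$ and $W_m$, the point $x_0'$ lies in any one window of level $j$ with probability at most $2^{-j}$. An interval of length $b^{-\ep n_0}$ meets $O(1)$ such windows. So there is $n\in[n_0,M]$ with
\begin{equation}\label{eq:spread}
\Ent(Y_n\mid\Theta_n)\ge\Inf(w_n;Y_n\mid\Theta_n)\ge(r-\rho/3)n.
\end{equation}

Let $\theta^*$ be the point of the cube $\Theta_n$ with the largest coordinates. Call the pair $(\Theta_n,Y_n)$ \emph{poor} if
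\[
\lg\nu_{n-h}(\theta^*,z)<(\us+\rho)(n-h)\qquad\text{for all }z\in Y_n.
\]
The intercepts lie in a bounded set, so $Y_n$ takes $O(b^{rn})$ values. By Lemma \ref{lem:LD}, for each $\Theta_n$ only $O(b^{(r-\rho)n})$ of these give a poor pair. Hence
\[
\Ent(Y_n\mid\Theta_n)\le rn-\rho n\,\PP(\text{poor})+O(1).
\]
By \eqref{eq:spread}, $\PP(\text{poor})\le1/2$ for large $n_0$. If the pair is not poor, then Lemma \ref{lem:windows} (iii) gives $\lg\nu_n(P')\ge(\us+\rho)(n-h)$. If it is poor, we still have \eqref{eq:fbound}. Therefore
\begin{equation}\label{eq:gain}
\EE\,\lg\nu_n(P')\ge(\us+\rho/2)n-o(n).
\end{equation}

Finally we count the windows for $P$. By \eqref{eq:greedy}, given $\theta$ and $m$, each possible value of $W_m$ has probability at most $b^{-(\us-\ep')m}$. So Lemma \ref{lem:windows} (i) gives
\[
\nu_{2M}(P)\ge b^{(\us-\ep')m}\,\EE\big[\nu_{2M-m}(P')\mid\theta,m\big].
\]
The same lemma and \eqref{eq:fbound} give
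\[
\lg\nu_{2M-m}(P')\ge\lg\nu_n(P')+\us(2M-m-n)-o(M).
\]
Take logarithms in the first inequality, apply Jensen's inequality, and average over $\theta$ and $m$. Using \eqref{eq:gain} and $n\ge M/A$, we obtain
\[
\int f_{2M}\ge2\us M-\ep'M+\frac{\rho n}2-o(M)\ge2\us M+\frac{3\rho}{8A}M-o(M).
\]
For large $M$ this contradicts the definition of $\us$. Hence $\us\ge D-r$.

By Lemma \ref{lem:dimlower} and Theorem \ref{thm:upper},
\[
\max\{\lg2,\ D-r\}\le\us\le\dim_H\Sigma\le\overline{\dim}_B\Sigma\le\max\{0,D-r\}.
\]
This proves Proposition \ref{prop:main} and Theorem \ref{thm:main}. \qed

\section{The hole at $0$}\label{sec:last}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Part (i) is Theorem \ref{thm:main} with $r=N=1$, because $\dim_HK_\beta(t)>0$ for $t<\tau(\beta)$.

For (ii), fix $t'\in(0,\tau(\beta))$. Choose $J$ and $m_0$ satisfying \eqref{eq:manyloops} for the hole $[0,t')$, with $r=N=1$ and $\gamma_0=\gamma$. Loops for $[0,t')$ are also loops for $[0,t)$ when $t\le t'$. By Proposition \ref{prop:main}, it is enough to show that this same $J$ satisfies \eqref{eq:growth} for the hole $[0,t)$ whenever $t$ is small.

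Let $\delta:=\frac12\dim_HK_\beta(t')$ and $\kappa:=\kappa(1,\beta,\delta)$, and choose $k_*$ with $\kappa\beta^{k_*}\ge4(k_*+1)$. Suppose that
\[
t\le t_1(1,\beta,\delta,|J|/2)\qquad\text{and}\qquad\beta^{k_*}t<t'.
\]
Let $\delta<d'<\dim_HK_\beta(t)$, and apply Lemma \ref{lem:small} to the middle half of $J$. For infinitely many $k$ we obtain at least $\beta^{d'k}$ disjoint $k$-safe subintervals of $J$, whose images under $F^k$ have length $\kappa/2$. By Lemma \ref{lem:branches} (ii), each image contains an open interval that some $F^j$ with $j\le k_*$ maps affinely onto an interval $(l,l+1)$. A point that visits $[0,t]+\Z$ during these $j$ steps ends in $[0,t')$. So the preimage of $(l+t',l+1)$ is $j$-safe.

Fix a loop $W$ of length $m_0$ for the hole $[0,t')$. Then $W^{[3]}\subseteq(t',1)$. Pulling $W$ back, we find a loop for $[0,t)$ inside each of the disjoint subintervals, with length between $k$ and $k+k_*+m_0$. Letting $d'\nearrow\dim_HK_\beta(t)$ gives \eqref{eq:growth}.
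\end{proof}

We close with the role of the hypotheses. Independence cannot be dropped. If $\gamma=\beta$ and $0<s\le t<\tau(\beta)$, the intersection is $K_\beta(t)$, whose dimension exceeds the predicted value.

Nor can the second hole be arbitrary. For $\beta=2.1$, the formula of \cite{AK24} gives $\tau(\beta)=1/(\beta^2-\beta)>0.1$, so $K_\beta(0.1)$ has positive dimension. This set misses $[20/21,1)$, since that interval is mapped into the hole. It is therefore disjoint from $K_q(20/21)$ for every $q$. Yet $\dim_HK_q(20/21)\to1$ as the integer $q$ tends to infinity, so the two dimensions add up to more than $1$ for large $q$.

Two questions remain open here. We have not determined the exact range of $(t,s)$ in which the formula of Theorem \ref{thm:two} holds. Also, for three or more bases our independence condition is stronger than pairwise multiplicative independence. It holds for almost every choice of bases. For distinct primes it would follow from Schanuel's conjecture, but it is not known in general. We expect that pairwise independence is enough in Theorem \ref{thm:main}.

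\end{document}
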